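\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fit}{\operatorname{Fit}}
\newcommand{\Hom}{\operatorname{Hom}}
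\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{Heights and Quasi-isometries of Solvable Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{quasi-isometry, metabelian group, solvable linear group, Fitting subgroup, harmonic cocycle}
\subjclass[2020]{Primary: 20F65, 20F16; Secondary: 37A20, 60B15}

\begin{abstract}
We prove that the rank of the quotient by the Fitting subgroup is a quasi-isometry invariant of finitely generated virtually nilpotent-by-abelian groups. These include the metabelian groups and the solvable linear groups in any characteristic. Within this class, the question of Farb and Mosher on the rigidity of nilpotent-by-cyclic groups therefore has a positive answer. We show more precisely that a quasi-isometry gives an isomorphism between the spaces of height functions of the two groups, and that corresponding heights agree up to a sublinear error in mean square. The proof uses affine actions attached to places of global fields, together with random walks on a measure coupling.
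\end{abstract}

\maketitle

\section{Heights}

\subsection{The Fitting corank}

Let $G$ be a finitely generated group whose commutator subgroup $G'$ is nilpotent. Then $A=G'/[G',G']$ is a finitely generated module over $\ZZ[G/G']$. A normal subgroup containing $G'$ is nilpotent exactly when its elements act unipotently on $A$, by Hall's criterion \cite{Ha}. So the elements acting unipotently form the largest nilpotent normal subgroup, the Fitting subgroup $\Fit(G)$.

\begin{definition}
A \emph{height} on $G$ is a homomorphism $G\to\RR$ vanishing on $\Fit(G)$. We write $\fh(G)$ for the space of heights. Its dimension $r(G)$, which is the rank of $G/\Fit(G)$, is the \emph{Fitting corank} of $G$.
\end{definition}

If $G_1$ is normal of finite index in $G$, then $\Fit(G_1)=G_1\cap\Fit(G)$, and so $r(G_1)=r(G)$. Hence $r$ extends to the class $\cS$ of finitely generated virtually nilpotent-by-abelian groups. This class contains the finitely generated metabelian groups and, by the Lie--Kolchin--Mal'cev theorem, the finitely generated solvable linear groups over all fields. A group in $\cS$ has $r=0$ exactly when it is virtually nilpotent, and $r\le1$ exactly when it is virtually nilpotent-by-cyclic.

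\begin{examples}\label{ex:basic}
(a) The groups $BS(1,n)$ with $n\ge2$, the lattices in $\mathrm{Sol}$, and $\ZZ\wr\ZZ$ have $r=1$. The last of these has finite index subgroups with arbitrarily large first Betti number, so $\dim\Hom(G,\RR)$ cannot be a geometric invariant.

(b) Let $U$ be a finitely generated multiplicative subgroup of a field, and let $R$ be the ring it generates. Then $r(R\rtimes U)$ is the rank of $U$. Baumslag's finitely presented group $\ZZ[x^{\pm1},(1+x)^{-1}]\rtimes\ZZ^2$ thus has $r=2$.
\end{examples}

\subsection{Characters attached to places}

Let $K$ be a local field, archimedean or not. We use its normalized absolute value, so that multiplication by $\xi$ scales Haar measure by $|\xi|$. In every case
\begin{equation}\label{eq:four}
|\xi+\xi'|\le4\max\{|\xi|,|\xi'|\}.
\end{equation}

\begin{definition}\label{def:branching}
A nonzero homomorphism $\chi\colon H\to\RR$ is \emph{branching} if $H$ has an action $h\xi=\rho(h)\xi+\tau(h)$ on a local field such that $\chi=-\log|\rho|$ and some element acts as a nontrivial translation.
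\end{definition}

\begin{proposition}\label{prop:span}
If $G$ is finitely generated and $G'$ is nilpotent, then $\fh(G)$ has a basis of branching characters.
\end{proposition}

\begin{proof}
Let $R$ be the quotient of $\ZZ[G/G']$ by the annihilator of $A$. Suppose that $g$ has infinite order in $G/\Fit(G)$. No positive power of $g$ is unipotent in $R$, so $g$ has infinite order in $R/\fp$ for one of the finitely many minimal primes $\fp$.

There is then a homomorphism from $R$ to a global field under which $g$ keeps infinite order. If $R/\fp$ has characteristic $p$, then $g$ is transcendental over $\FF_p$, and we take the residue field of a maximal ideal of $(R/\fp)\otimes_{\FF_p[g]}\FF_p(g)$. In characteristic zero we take a closed point of $\Spec((R/\fp)\otimes\QQ)$. Any such point will do if $g$ is algebraic. Otherwise $g$ defines a dominant map to the affine line, and we take a point where its value is an integer greater than $1$.

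By induction on the rank, we find homomorphisms $\rho_1,\dots,\rho_k$ from $R$ to global fields such that every element of infinite order in $G/\Fit(G)$ keeps infinite order under some $\rho_i$. Consider the heights $-\log|\rho_i(\cdot)|_v$, where $v$ runs over all places. Finitely many are nonzero. Together they map $G/\Fit(G)$ to a Euclidean space with finite kernel and discrete image, by the elementary half of the $S$-unit theorem. The image therefore spans a space of dimension $r(G)$, and these heights span $\fh(G)$.

It remains to see that the nonzero ones are branching. Fix one of them, let $K$ be the completion at $v$, and put $\rho=\rho_i$. Since $A$ is a finitely generated faithful $R$-module, $A\otimes_RK\ne0$. So there is a nonzero homomorphism $\tau_0\colon G'\to K$ with $\tau_0(gag^{-1})=\rho(g)\tau_0(a)$. Choose $t\in G$ with $\rho(t)\ne1$, and put
\[
\tau(g)=\frac{\tau_0(gtg^{-1}t^{-1})}{1-\rho(t)} .
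\]
Then $\tau(gg')=\tau(g)+\rho(g)\tau(g')$, and $\tau=\tau_0$ on $G'$. This gives the required action.
\end{proof}

\begin{remark}
The non-archimedean characters in this proof are among those studied by Bieri and Groves \cite{BG}. We include the archimedean ones as well, as in the adelic amoebas of Einsiedler, Kapranov and Lind \cite{EKL}. For a polycyclic group only the archimedean ones are nonzero.
\end{remark}

\subsection{Couplings}\label{ss:couplings}

Let $G$ and $H$ be quasi-isometric finitely generated groups. By Shalom's form of Gromov's criterion \cite[Thm.~2.1.2]{Sh}, there is a second countable locally compact space $\Omega$ with commuting free actions by homeomorphisms, $H$ on the left and $G$ on the right, which have compact open fundamental domains $X$ for $H$ and $Y$ for $G$. Define $\kappa\colon\Omega\to H$ and $\lambda\colon\Omega\to G$ by $\omega\in\kappa(\omega)X$ and $\omega\in Y\lambda(\omega)$. Each takes finitely many values on a compact set. Put
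\[
\alpha(x,g)=\kappa(xg),\qquad x\cdot g=\alpha(x,g)^{-1}xg,\qquad h*y=hy\lambda(hy)^{-1}.
\]
The last two formulas define actions of $G$ on $X$ and of $H$ on $Y$, and $\alpha(x,gg')=\alpha(x,g)\alpha(x\cdot g,g')$. Each $\alpha(x,\cdot)$ is a quasi-isometry from $G$ to $H$.

If $G$ is amenable, then $X$ carries an ergodic $G$-invariant probability measure $\mu$. Its $H$-invariant extension to $\Omega$, also written $\mu$, is $G$-invariant. Its restriction to $Y$ is finite, nonzero, and invariant under $*$. We call $(\Omega,\mu)$ a \emph{coupling}. It gives linear maps $T\colon\Hom(H,\RR)\to\Hom(G,\RR)$ and $T'\colon\Hom(G,\RR)\to\Hom(H,\RR)$ by
\[
T\chi(g)=\int_X\chi(\alpha(x,g))\,d\mu(x),\qquad
T'\varphi(h)=\frac1{\mu(Y)}\int_Y\varphi(\lambda(hy))\,d\mu(y).
\]

We write $|g|$ for word length. The letter $C$ denotes a constant that may change from line to line. It may depend on the groups, the coupling, and other data fixed once and for all.

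\section{Main results and examples}

\subsection{Invariance of heights}

\begin{theorem}\label{thm:main}
Let $G$ and $H$ be quasi-isometric finitely generated groups with $G'$ nilpotent, and fix a coupling. Let $\chi$ lie in the span of the branching characters of $H$.

\textup{(a)} We have $T\chi\in\fh(G)$ and $T'T\chi=\chi$.

\textup{(b)} As $n\to\infty$,
\[
\sup_{|g|\le n}\bigl\|\chi(\alpha(\cdot,g))-T\chi(g)\bigr\|_{L^2(X)}=o(n).
\]

\textup{(c)} If $H'$ is also nilpotent, then $T$ restricts to an isomorphism $\fh(H)\to\fh(G)$ with inverse $T'$.
\end{theorem}

Branching characters pull back under surjections. Passing to subgroups of finite index and using Proposition \ref{prop:span}, we get the following consequences.

\begin{corollary}\label{cor:rank}
Let $G\in\cS$, and let $H$ be a finitely generated group quasi-isometric to $G$. If $H\in\cS$, then $r(H)=r(G)$. In general, every quotient of $H$ that lies in $\cS$ has Fitting corank at most $r(G)$.
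\end{corollary}

\begin{corollary}\label{cor:cyclic}
If a group in $\cS$, for instance a finitely generated metabelian or solvable linear group, is quasi-isometric to a finitely generated nilpotent-by-cyclic group, then it is virtually nilpotent-by-cyclic.
\end{corollary}

\begin{remark}
Farb and Mosher asked whether nilpotent-by-cyclic groups are quasi-isometrically rigid \cite[Question~2]{FM2}. Some restriction on the second group is unavoidable, because Dyubina \cite{Dy} found a group quasi-isometric to $\ZZ\wr\ZZ$ that is not virtually solvable. Corollary \ref{cor:cyclic} answers the question within $\cS$. As a first step toward classifying metabelian groups, Farb and Mosher also proposed to view them as spaces fibred over a Euclidean base \cite[\S6]{FM2}. Theorem \ref{thm:main} identifies a base that is geometrically determined, namely the dual of $\fh(G)$.
\end{remark}

\begin{remark}\label{rem:earlier}
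Stronger, pointwise control of heights is known for particular families. It is due to Farb and Mosher \cite{FM1} for finitely presented nonpolycyclic abelian-by-cyclic groups, to Eskin, Fisher and Whyte \cite{EFW} for $\mathrm{Sol}$ and lamplighters over $\ZZ$, to Peng \cite{Pe} for nondegenerate unimodular split abelian-by-abelian Lie groups, and to Genevois and Tessera \cite{GT} for lamplighters over $\ZZ^d$ with $d\ge2$. The lamp groups in these results are finite. A recent preprint \cite{OA} proves that the virtually polycyclic groups form a rigid class. Theorem \ref{thm:main} assumes no finite presentation, finite rank, splitting, or model space.
\end{remark}

\begin{examples}
(a) The Fitting corank is additive under direct products. So if $G,G_1\in\cS$ and $G\times G_1$ is quasi-isometric to $G$, then $G_1$ is virtually nilpotent.

(b) Let $\Gamma_k$ be the group of Example \ref{ex:basic}(b) where $U\subset\QQ(x)^\times$ is generated by $x$ and the first $k$ primes, so that $\Gamma_0=\ZZ\wr\ZZ$. All these groups are torsion-free of infinite rank, and their rings all have Krull dimension $2$. Since $r(\Gamma_k)=k+1$, no two are quasi-isometric.
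\end{examples}

\subsection{Heights and cocycles}\label{ss:cocycles}

Fix a symmetric probability measure $\nu$ on $G$ whose support $S$ is finite and generates $G$, with $\nu(1)\ge1/2$. Let $\cZ$ be the Hilbert space of functions $c\colon X\times G\to\RR$ such that
\[
c(x,gg')=c(x,g)+c(x\cdot g,g'),\qquad
\|c\|^2=\sum_{s\in S}\nu(s)\int_Xc(x,s)^2\,d\mu<\infty .
\]
For $f\in L^2(X)$ put $df(x,g)=f(x\cdot g)-f(x)$. A limit in $\cZ$ of such cocycles is an \emph{almost coboundary}. Since
\[
\langle c,df\rangle=-2\int_Xf(x)\sum_s\nu(s)c(x,s)\,d\mu,
\]
the orthogonal complement of the almost coboundaries consists of the \emph{harmonic} cocycles, those with $\sum_s\nu(s)c(x,s)=0$ almost everywhere. Homomorphisms $G\to\RR$ are harmonic.

\begin{theorem}\label{thm:cocycle}
Let $G$ and $H$ be as in Theorem \ref{thm:main}, and let $\chi$ be a branching character of $H$. Then the cocycle $b=\chi\circ\alpha$ is the sum of an element of $\fh(G)$ and an almost coboundary.
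\end{theorem}

The use of couplings to transfer reduced cohomology is due to Shalom \cite{Sh}. He controls the transferred classes for groups whose reduced first cohomology comes from finite-dimensional representations. Metabelian groups need not have this property, so the proof of Theorem \ref{thm:cocycle} has to use the geometry of $\chi$.

\begin{example}
Let $G=(\ZZ/2)\wr\ZZ^3$ act on $X=\{\pm1\}^{\ZZ^3}$ by flips and shifts. The change in the formal sum of all coordinates is a cocycle $c$ of mean zero, bounded on generators. The squared norm of $c(\cdot,g)$ is four times the number of lamps lit by $g$. By transience this grows linearly along the random walk. So $c$ is not an almost coboundary (see \eqref{eq:subdiff}), and neither is $c-\varphi$ for any homomorphism $\varphi$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:cocycle}]
By linearity, $b=\chi\circ\alpha=\varphi+e$ with $\varphi\in\fh(G)$ and $e$ an almost coboundary. Each $e(\cdot,g)$ has mean zero, so $\varphi=T\chi$. For every $f\in L^2(X)$,
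\[
\|e(\cdot,g)\|_2\le2\|f\|_2+C|g|\,\|e-df\|,
\]
which gives (b).

Regard functions on $X$ as $H$-invariant functions on $\Omega$. Then $b(\omega,g)=\chi(\kappa(\omega g))-\chi(\kappa(\omega))$. Fix $h\in H$ and put $g_y=\lambda(hy)^{-1}$, so that $h*y=hyg_y$. Define
\[
I(c)=\frac1{\mu(Y)}\int_Yc(y,g_y)\,d\mu(y).
\]
This functional is continuous on $\cZ$, because $g_y$ takes finitely many values and finitely many translates of $X$ cover $Y$. It vanishes on coboundaries, because $df(y,g_y)=f(h*y)-f(y)$. Hence $I(b)=I(\varphi)=-T'\varphi(h)$. On the other hand,
\[
b(y,g_y)=\chi(\kappa(h*y))-\chi(\kappa(y))-\chi(h),
\]
so $I(b)=-\chi(h)$. This proves (a).

If $H'$ is nilpotent, then $T$ embeds $\fh(H)$ in $\fh(G)$ by (a) and Proposition \ref{prop:span}. Exchanging the groups gives $r(G)\le r(H)$, and (c) follows.
\end{proof}

\section{Random walks and the proof of Theorem \ref{thm:cocycle}}

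Throughout this section $\chi=-\log|\rho|$ is branching, with $K$, $\rho$ and $\tau$ as in Definition \ref{def:branching}. Put $N=\Fit(G)$ and $Q=G/N$. Let $q\colon G\to Q$ be the projection, and let $\bar q\colon G\to\ZZ^d$ be its composition with the quotient by torsion. Write
\[
b=\varphi+\gamma+e,\qquad c=\gamma+e,\qquad\sigma=\|\gamma\|,
\]
where $\varphi\in\fh(G)$, the cocycle $\gamma$ is harmonic and orthogonal to $\fh(G)$, and $e$ is an almost coboundary. We must show that $\sigma=0$.

If $\sigma>0$, then a random walk closed up to an element of $N$ changes the height $b$ by a martingale-like amount. Because $\chi$ is branching, it also tends to end on a new branch. We will show that an element commuting with such random loops can hardly move at all. Since $N$ is nilpotent, this eventually applies to the loops themselves.

\subsection{Merging heights}

For $h,h'\in H$ put
\[
m(h,h')=-\log\max\bigl\{|\rho(h)|,\,|\rho(h')|,\,|\tau(h)-\tau(h')|\bigr\}.
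\]
When $K$ is non-archimedean, this is the level in the tree of balls at which the images of the unit ball under $h$ and $h'$ merge. Write $b_x(g)=b(x,g)$ and $m_x(g,g')=m(\alpha(x,g),\alpha(x,g'))$. The function $m_x$ is symmetric and $m_x(g,g')\le b_x(g)$. With $\delta=\log4$, the definitions and \eqref{eq:four} give
\begin{align}
m_x(gg_1,gg_2)&=b_x(g)+m_{x\cdot g}(g_1,g_2),\label{eq:equiv}\\
m_x(g_1,g_3)&\ge\min\{m_x(g_1,g_2),m_x(g_2,g_3)\}-\delta.\label{eq:ultra}
\end{align}
Define the \emph{depth} and the \emph{displacement} of $g$ at $x$ by
\begin{align*}
D(x,g)&=\min\{0,b_x(g)\}-m_x(1,g),\\
L(x,g)&=b_x(g)-2m_x(1,g)=|b_x(g)|+2D(x,g).
\end{align*}
Both are nonnegative, and $L(x\cdot g,g^{-1})=L(x,g)$.

\begin{lemma}\label{lem:geom}
\textup{(a)} $m_x(g,gg')\ge b_x(g)-L(x\cdot g,g')$.

\textup{(b)} $L(x,gg')\le L(x,g)+L(x\cdot g,g')+2\delta$.

\textup{(c)} $|m_x(g_0,gg')-m_x(g_0,g)|\le L(x\cdot g,g')+\delta$.

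\textup{(d)} If $g_0,\dots,g_k$ is a path in the Cayley graph, then
\[
m_x(g_0,g_k)\ge\min_jb_x(g_j)-C\log(k+2).
\]
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:equiv} and $L(x,g)\ge-m_x(1,g)$. For (b), suppose first that $m_x(1,g)\le m_x(g,gg')$. Then \eqref{eq:ultra} gives
\[
L(x,gg')\le L(x,g)+b_{x\cdot g}(g')+2\delta,
\]
and $b_{x\cdot g}(g')\le L(x\cdot g,g')$. The other case is symmetric. For (c), use (b) and the identity
\[
2m_x(g_0,g)=b_x(g_0)+b_x(g)-L(x\cdot g_0,g_0^{-1}g).
\]
For (d), note that $L(x,s)\le C$ for $s\in S$, and apply \eqref{eq:ultra} while repeatedly bisecting the path.
\end{proof}

\subsection{Reminder on random walks}

Let $s_1,s_2,\dots$ be independent with law $\nu$, and put $g_k=s_1\cdots s_k$. From now on $x$ is random with law $\mu$, and is independent of all random group elements. For any such element $g$, the point $x\cdot g$ again has law $\mu$ and is independent of all of them. The norms $\|\cdot\|_p$ refer to all the randomness. In an identity or inequality between random variables, $o(n)$ denotes a term whose $L^2$ norm is $o(n)$.

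We use Kakutani's random ergodic theorem \cite{Ka}: if the steps are independent with a common law whose support generates $G$, then the map $(x,s_1,s_2,\dots)\mapsto(x\cdot s_1,s_2,\dots)$ is ergodic.

The next lemma is the forward--backward martingale estimate of Lyons and Zheng \cite{LZ}. It was applied to walks in trees and hyperbolic spaces in \cite{NPSS}.

\begin{lemma}\label{lem:LZ}
For $\beta\in\cZ$ and $p\in\{2,4\}$,
\[
\Bigl\|\max_{j\le k}|\beta(x,g_j)|\Bigr\|_p\le C\sqrt k\,\max_{s\in S}\|\beta(\cdot,s)\|_p .
\]
\end{lemma}

\begin{proof}
Put $x_i=x\cdot g_i$, $\beta_i=\beta(x_{i-1},s_i)$, and $u(x)=\sum_s\nu(s)\beta(x,s)$. The variables $\beta_i-u(x_{i-1})$ are martingale differences. So are the variables $-\beta_i-u(x_i)$ taken in reverse order, because $(x_k,s_k^{-1},\dots,s_1^{-1})$ has the same law as $(x,s_1,\dots,s_k)$. Summed over $i\le j$, the first sequence minus the second equals $2\beta(x,g_j)+u(x_j)-u(x)$. Now apply the inequalities of Doob and Burkholder.
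\end{proof}

Applying the lemma to $e-df$, with $df$ close to $e$, gives
\begin{equation}\label{eq:subdiff}
\|e(x,g_k)\|_2=o(\sqrt k).
\end{equation}

For almost every fixed $x$, the process $(\gamma(x,g_k),\bar q(g_k))$ is a martingale. By the ergodic theorem, its averaged conditional covariances converge almost surely, and the conditional Lindeberg condition holds. The limiting cross covariances vanish because $\gamma\perp\fh(G)$. The martingale central limit theorem \cite[Cor.~3.1]{HH} therefore gives, for almost every fixed $x$,
\begin{equation}\label{eq:clt}
k^{-1/2}\bigl(\gamma(x,g_k),\bar q(g_k)\bigr)\Longrightarrow\mathcal N(0,\sigma^2)\otimes\mathcal N(0,\Sigma).
\end{equation}
Here $\Sigma$ is the covariance matrix of $\bar q(s_1)$, which is positive definite. (For harmonic cocycles viewed as martingales, see also \cite{EO}.)

\begin{lemma}\label{lem:bridge}
Let $g=g_{n^2}$. For $x\in X$ and $\zeta\in Q$, let $F_n(x,\zeta)$ be the mean of $c(x,g)$ conditional on $q(g)=\zeta$. Then $\|F_n(x,q(g))\|_2=o(n)$.
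\end{lemma}

\begin{proof}
Fix $0<\theta<1$, and put $k=\lfloor(1-\theta)n^2\rfloor$. Let $u$ be the truncation of the identity function on $\RR$ at $\pm1/\theta$, and put $U=u(\gamma(x,g_k)/n)$. The cocycle $c=b-\varphi$ is bounded on generators. So Lemma \ref{lem:LZ} and \eqref{eq:subdiff} give
\[
\limsup_{n\to\infty}\|c(x,g)/n-U\|_2\le C\sqrt\theta .
\]
As $\theta$ is arbitrary and $U$ is bounded, it suffices to show that $\EE[U\mid x,q(g)]\to0$ in probability.

Let $p_j$ be the law of $q(g_j)$. Then
\begin{equation}\label{eq:cond}
\EE[U\mid x,\,q(g)=\zeta]=\EE\Bigl[U\,\frac{p_{n^2-k}(\zeta-q(g_k))}{p_{n^2}(\zeta)}\Bigm|x\Bigr].
\end{equation}
By the local limit theorem on $Q$, the function $j^{d/2}p_j(\zeta)$ differs uniformly by $o(1)$ from a fixed positive Gaussian function of $\bar\zeta/\sqrt j$, where $\bar\zeta$ is the image of $\zeta$ in $\ZZ^d$. Fix $R$. For $|\bar\zeta|\le Rn$, the ratio in \eqref{eq:cond} is thus uniformly $\Phi(\bar\zeta/n,\bar q(g_k)/n)+o(1)$, with $\Phi$ bounded and Lipschitz. Since $u$ is odd, \eqref{eq:clt} shows that \eqref{eq:cond} tends to $0$ for almost every $x$, uniformly in such $\zeta$. Finally, $\PP(|\bar q(g)|>Rn)\le C/R^2$.
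\end{proof}

\subsection{A Hardy inequality}

We now show that the walk rarely ends above its starting point on the same branch. This is the only part of the proof that uses the translations in $H$ or the fundamental domain $Y$.

\begin{proposition}\label{prop:hardy}
We have
\[
\lim_{\eps\to0}\ \limsup_{n\to\infty}\ \PP\bigl(m_x(1,g_{n^2})\ge-\eps n\bigr)=0 .
\]
\end{proposition}

\begin{proof}
Let $H$ act on $K\times\RR$ by $h(\xi,t)=(h\xi,t+\chi(h))$. This action preserves the measure $e^t\,d\xi\,dt$. Let $\cH$ be the Hilbert space of $H$-equivariant measurable maps $f\colon\Omega\to L^2(K\times\RR)$ that are square integrable over $X$. We write $\|f\|_X$ and $\|f\|_Y$ for the $L^2$ norms over $X$ and $Y$. Then $\|f\|_Y\le C\|f\|_X$ for $f\in\cH$. The formula $\pi(g)f(\omega)=f(\omega g)$ defines a unitary representation of $G$ on $\cH$. Put
\[
\cE(f)=\max_{s\in S}\|\pi(s)f-f\|_X .
\]
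For an integer $r\ge1$ let
\[
W_r=\{(\xi,t):-2r\le t\le-r,\ |\xi|\le e^{-t}\}.
\]
The measure of $W_r$ lies between $r/C$ and $Cr$.

\begin{lemma}\label{lem:hardy}
Every $f\in\cH$ satisfies $\|\one_{W_r}f\|_X\le C\bigl(r^{-1/2}\|f\|_X+r\,\cE(f)\bigr)$.
\end{lemma}

\begin{proof}
We have $h^{-1}f(h*y)=f(y\lambda(hy)^{-1})$. When $h$ is a generator of $H$, the element $\lambda(hy)$ lies in a fixed finite set. This gives
\begin{equation}\label{eq:transfer}
\|h^{-1}f(h*\cdot)-f\|_Y\le C|h|\,\cE(f)
\end{equation}
for generators. It follows for all $h$ by the triangle inequality, since $*$ preserves the measure.

Choose $u_0\in H$ acting as a translation, with $|\tau(u_0)|\ge1$, and choose $v\in H$ with $|\rho(v)|\ge4e$. Then $u_i=v^iu_0v^{-i}$ is the translation by $\rho(v)^i\tau(u_0)$. By \eqref{eq:four}, $|\tau(u_i)-\tau(u_j)|\ge(4e)^i/4$ for $i>j\ge0$. Hence the sets $u_iW_r$ with $2r+2\le i\le3r+2$ are pairwise disjoint. For one of these indices,
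\[
\|\one_{u_iW_r}f\|_Y\le r^{-1/2}\|f\|_Y .
\]
Since $|u_i|\le Cr$, inequality \eqref{eq:transfer} gives
\[
\|\one_{W_r}f\|_Y\le\|\one_{u_iW_r}f\|_Y+Cr\,\cE(f).
\]
Finally, finitely many sets $Yg$ cover $X$, so $\|\one_{W_r}f\|_X\le C(\|\one_{W_r}f\|_Y+\cE(f))$.
\end{proof}

Fix $R\ge1$ and $0<\eps<1$, and put $r=\lceil\eps n\rceil$ and $g=g_{n^2}$. Let
\[
W=\{(\xi,t):|t|\le(R+2)n,\ |\xi|\le4e^{-t}\}.
\]
Let $f_0\in\cH$ take the value $\one_W$ at every point of $X$, so that $\|f_0\|_X^2\le CRn$. Put $P=\sum_s\nu(s)\pi(s)$ and $f=P^{n^2}f_0$. Then $f(x)$ is the average over $g$ of $\one_{\alpha(x,g)W}$. Since $0\le P\le1$, the spectral theorem gives
\[
\sum_s\nu(s)\|\pi(s)f-f\|_X^2=2\langle(1-P)f,f\rangle\le\|f_0\|_X^2/n^2 .
\]

Suppose that $m_x(1,g)\ge-r$ and $|b_x(g)|\le Rn$. Then $|\tau(\alpha(x,g))|\le e^r$, so $W_r\subset\alpha(x,g)W$ by \eqref{eq:four}. By the Cauchy--Schwarz inequality and Lemma \ref{lem:hardy}, the probability of this event is at most
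\[
\frac Cr\int_X\langle f(x),\one_{W_r}\rangle\,d\mu
\le\frac C{\sqrt r}\,\|\one_{W_r}f\|_X
\le C\sqrt{Rn}\,\Bigl(\frac1r+\frac{\sqrt r}n\Bigr).
\]
The right side tends to $C\sqrt{R\eps}$. Also $\PP(|b_x(g)|>Rn)\le C/R^2$ by Lemma \ref{lem:LZ}. Taking $R=\eps^{-1/2}$ proves Proposition \ref{prop:hardy}.
\end{proof}

\subsection{Random loops}

We next extend $g=g_{n^2}$ by a short path so as to land in $N$. Let $v$ range over the $2d$ standard basis vectors of $\ZZ^d$ and their negatives, and view $\varphi$ as a linear form on $\ZZ^d$. For a large fixed integer $J$, the formula
\[
\nu_v(s)=\nu(s)\bigl(1+J^{-1}\langle\Sigma^{-1}v,\bar q(s)\rangle\bigr)
\]
defines a probability measure with support $S$, under which $\bar q$ has mean $v/J$. Since $\nu$ is symmetric and $c\perp\fh(G)$,
\begin{equation}\label{eq:drift}
\sum_s\nu_v(s)\int_Xb(x,s)\,d\mu=\varphi(v)/J .
\end{equation}

Write $-\bar q(g)=\sum_v\ell_vv$ with integers $\ell_v\ge0$ whose sum $\ell$ is minimal. Go through the vectors $v$ in a fixed order in which $\varphi(v)$ is nonincreasing, and for each one take $J\ell_v$ new independent steps with law $\nu_v$. Then append a shortest word that brings the total product into $N$, chosen according to the remaining element of $Q$. Let $w$ be the word appended to $g$ in this way. Given $q(g)$, it is independent of $g$.

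\begin{definition}
The random element $a=gw\in N$ is a \emph{loop of scale $n$}.
\end{definition}

\begin{proposition}\label{prop:loops}
Let $a$ be a loop of scale $n$, and assume that $\sigma>0$.

\textup{(a)} $\|L(x,a)\|_4\le Cn$.

\textup{(b)} Both $\EE[b_x(a)\mid x]$ and $\EE[b_x(a)\mid x\cdot a]$ are $o(n)$.

\textup{(c)} $\PP(b_x(a)\ge\sigma n\mid x)$ converges in $L^1(X)$ to a constant greater than $1/7$.

\textup{(d)} For every $\theta>0$ there is $\eps>0$ such that
\[
\limsup_{n\to\infty}\int_X\Bigl(\tfrac14-\PP(D(x,a)\ge\eps n\mid x)\Bigr)^{+}d\mu\le\theta .
\]
\end{proposition}

\begin{proof}
We have $\|\ell\|_4\le Cn$, and $w$ has length at most $C(\ell+1)$. Lemmas \ref{lem:geom}(d) and \ref{lem:LZ} give $\|L(x,g)\|_4\le Cn$. Part (a) then follows from Lemma \ref{lem:geom}(b).

Condition on $g$. Each block of $w$ starts at a point of law $\mu$ that is independent of the steps in the block. By \eqref{eq:drift} and the random ergodic theorem, $b$ stays within $o(\ell)$ of a linear function of slope $\varphi(v)/J$ along the whole block. The final correcting word has length $O(1+\sqrt\ell)$ in $L^2$. So along $w$, with a maximal error $o(n)$, the function $b_x$ follows a concave function running from $b_x(g)$ to $b_x(g)-\varphi(g)=c(x,g)$. With \eqref{eq:subdiff} and Lemma \ref{lem:geom}(d), this gives
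\begin{align}
b_x(a)&=c(x,g)+o(n)=\gamma(x,g)+o(n),\label{eq:ba}\\
m_x(g,a)&\ge\gamma(x,g)+\min\{0,\varphi(g)\}-o(n).\label{eq:mga}
\end{align}

The first half of (b) follows from \eqref{eq:ba}, because $\gamma$ is harmonic. For the second half put $y=x\cdot a$. This point is independent of $(g,w)$, and $c(x,g)=-c(y\cdot w^{-1},g^{-1})$. Since $g^{-1}$ has the same law as $g$,
\[
\EE[c(x,g)\mid y,w,q(g)]=-F_n(y\cdot w^{-1},-q(g)).
\]
This is $o(n)$ by Lemma \ref{lem:bridge}.

Part (c) follows from \eqref{eq:ba} and \eqref{eq:clt}, since a standard normal variable exceeds $1$ with probability greater than $1/7$.

For (d), consider the event
\[
\gamma(x,g)\ge0,\qquad\varphi(g)\ge0,\qquad m_x(1,g)<-2\eps n .
\]
On it, both $b_x(a)$ and $m_x(g,a)$ are at least $-o(n)$, by \eqref{eq:ba} and \eqref{eq:mga}. Outside a set of probability $o(1)$, inequality \eqref{eq:ultra} then forces $m_x(1,a)<-2\eps n+\delta$, and hence $D(x,a)\ge\eps n$. By \eqref{eq:clt}, for almost every $x$ the first two conditions hold with limiting probability at least $1/4$. By Proposition \ref{prop:hardy}, the third fails with probability at most $\theta+o(1)$ when $\eps$ is small.
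\end{proof}

\subsection{Commutators of loops. Proof of Theorem \ref{thm:cocycle}}

Suppose that $\sigma>0$. A \emph{word of weight $j$} is a sequence $z=z_n$ of random elements of $N$ obtained as follows. Fix an element of the $j$th term of the lower central series of a free group, and fix numbers $\eta_i>0$. Then substitute for the free generators independent loops of scales $\lceil\eta_in\rceil$. By Proposition \ref{prop:loops}(a) and Lemma \ref{lem:geom}(b), $\|L(x,z)\|_4=O(n)$. We call $z$ \emph{negligible} if $L(x,z)/n\to0$ in probability. By the $L^4$ bound, this is the same as $L(x,z)=o(n)$.

\begin{lemma}\label{lem:descent}
If all words of weight $j+1$ are negligible, then so are all words of weight $j$.
\end{lemma}

\begin{proof}
Let $z$ have weight $j$. Fix $\eta>0$, and let $a$ be a loop of scale $\lceil\eta n\rceil$ independent of $z$. We will let $n\to\infty$ first and $\eta\to0$ afterwards, and the constants $C$ will not depend on $\eta$. Put
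\begin{align*}
B&=b_x(a),&Z&=b_x(z),&D&=D(x,z),\\
B'&=b_{x\cdot z}(a),&Z'&=b_{x\cdot a}(z),&D'&=D(x\cdot a,z).
\end{align*}
Each primed variable has the same law as the unprimed one. By Proposition \ref{prop:loops}(b),
\begin{equation}\label{eq:orth}
\EE[BV]=o(n^2)
\end{equation}
whenever $\|V\|_2=O(n)$ and $V$ is a function either of $(x,z)$ or of $(x\cdot a,z)$.

The commutator $(az)^{-1}za$ has weight $j+1$, so it is negligible. Hence $B+Z'=Z+B'+o(n)$. Since $\EE B^2=\EE B'^2$, it follows from \eqref{eq:orth} that
\[
\EE(B-B')^2=2\,\EE[B(B-B')]=2\,\EE[B(Z-Z')]+o(n^2)=o(n^2).
\]
Therefore $Z'=Z+o(n)$.

Now consider the quadrilateral with vertices $1,z,za,a$. Put $\Lambda=L(x,a)+L(x\cdot z,a)$, so that $|B|\le\Lambda$, and $\|\Lambda\|_4\le C\eta n$ for large $n$. By \eqref{eq:equiv} and Lemma \ref{lem:geom}(a),(c), the merging heights of the four sides satisfy
\begin{equation}\label{eq:sides}
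\begin{aligned}
m_x(1,z)&=\min\{0,Z\}-D,\\
m_x(a,za)&=\min\{0,Z\}-(D'-B)+o(n),\\
m_x(1,a),\ m_x(z,za)&\ge\min\{0,Z\}-\Lambda.
\end{aligned}
\end{equation}
By \eqref{eq:ultra}, each of the four is at least the minimum of the other three, less $2\delta$. Applying this to the first two sides gives
\begin{equation}\label{eq:tie}
\max\{\Lambda,D\}=\max\{\Lambda,D'-B\}+o(n).
\end{equation}

\emph{The depth of $z$ is $o(n)$.} Fix $\eps>0$, and put $\psi(t)=\max\{t,\eps n\}$. Where $2\Lambda\le\eps n$ we have $\eps n-B\ge\Lambda$, so \eqref{eq:tie} gives $\psi(D')=\psi(D+B)+o(n)$. Elsewhere \eqref{eq:tie} still gives $|D'-B-D|\le2\Lambda+o(n)$. Since $\EE[B\psi(D')]$ and $\EE[B\psi(D)]$ are $o(n^2)$ by \eqref{eq:orth}, we obtain
\begin{align*}
\EE\bigl[B\bigl(\psi(D+B)-\psi(D)\bigr)\bigr]
&\le2\,\EE[\Lambda^2;\,2\Lambda>\eps n]+o(n^2)\\
&\le C\eta^4\eps^{-2}n^2+o(n^2).
\end{align*}
The integrand on the left is nonnegative, because $\psi$ is nondecreasing. It equals $B^2$ where $D\ge\eps n$ and $B\ge0$. Given $x$, the variables $D$ and $B$ are independent. So by Proposition \ref{prop:loops}(c), the left side is at least
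\[
\sigma^2\eta^2n^2\bigl(\tfrac17\PP(D\ge\eps n)-o(1)\bigr).
\]
Thus $\limsup_n\PP(D\ge\eps n)\le C\eta^2/(\sigma\eps)^2$. As $D$ does not depend on $\eta$, this upper limit is zero. Hence $D=o(n)$, and also $D'=o(n)$.

\emph{The height of $z$ is $o(n)$.} Suppose not. Replacing $z$ by $z^{-1}$ if necessary, there are $\eps,p>0$ such that $\PP(Z\ge\eps n)\ge p$ for infinitely many $n$. We consider only these $n$. By Proposition \ref{prop:loops}(d) there is $\eps'>0$, independent of $\eta$, for which the event
\[
Z\ge\eps n,\qquad D(x,a)\ge\eps'\eta n
\]
has probability at least $p/8-o(1)$. On this event
\[
m_x(1,a)\le\min\{0,B\}-\eps'\eta n,
\]
while \eqref{eq:sides} gives $m_x(1,z)=o(n)$ and $m_x(a,za)=B+o(n)$. So outside a set of probability $o(1)$, the remaining side must satisfy
\[
m_x(z,za)\le m_x(1,a)+2\delta\le0 .
\]
Lemma \ref{lem:geom}(a) then gives $L(x\cdot z,a)\ge Z\ge\eps n$. But this has probability at most $C\eta^2/\eps^2$, which is less than $p/8$ for small $\eta$. This contradiction shows that $Z=o(n)$.

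We conclude that $L(x,z)=|Z|+2D=o(n)$.
\end{proof}

Since $N$ is nilpotent, words of large weight are trivial, and so they are negligible. By Lemma \ref{lem:descent} and descending induction, a loop of scale $n$ is itself negligible. This contradicts Proposition \ref{prop:loops}(c). Hence $\sigma=0$ and $b=\varphi+e$, which proves Theorem \ref{thm:cocycle}. \qed

\section{Finer invariants}

We close with two stronger statements that our argument does not prove.

\subsection{Pointwise control}

Theorem \ref{thm:main}(b) concerns the random quasi-isometry $\alpha(x,\cdot)$ and holds in mean square. It does not say that every quasi-isometry carries cosets of $\Fit(G)$ to within bounded distance of cosets of $\Fit(H)$. For the families in Remark \ref{rem:earlier}, statements of that kind are a main step toward classification.

\subsection{The Bieri--Strebel invariant}

For metabelian $G$, the characters coming from non-archimedean valuations form a polyhedral cone in $\fh(G)$. It is the cone over the complement of the Bieri--Strebel invariant \cite{BS,BG}. Theorem \ref{thm:main}(c) identifies the ambient spaces of these cones for two quasi-isometric metabelian groups. We have not shown that $T$ carries one cone onto the other. A direct attempt would need to control $b$ along exponentially long paths in a half-space, and a mean square estimate is too weak for that.

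\end{document}
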